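\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\Sp{{\mathbb S}^2}
\def\BB{{\mathcal B}}
\def\EE{{\mathcal E}}
\def\GG{{\mathcal G}}
\def\KK{{\mathcal K}}
\def\PP{{\mathcal P}}
\def\eps{{\varepsilon}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform relaxation for the Boltzmann \& Landau equations]
{Exponential relaxation for the homogeneous Boltzmann \& Landau equations,
uniformly in the collision law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the relative entropy decays exponentially along the spatially
homogeneous Boltzmann and Landau equations with hard potentials, at a rate which
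depends only on two-sided bounds for the momentum transfer. The data are arbitrary
densities of finite energy and entropy. The collision kernel may be integrable or not,
need not be a product, and may be just a measurable family of measures. This gives the
uniform trend to equilibrium in the grazing collision limit that was predicted by
Mischler and Tristani. Moreover, every rate below that of the linearized equation is
achieved, uniformly in a neighbourhood of the Landau operator or of any non-cutoff
operator. No smoothness and no lower bound of the solution is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Models and main result}
We study the relaxation of a velocity distribution $f_t(v)$, $v\in\R^3$, under elastic
binary collisions. A pair of velocities is written
$$
v=z+\tfrac r2\sigma,\qquad v_*=z-\tfrac r2\sigma,\qquad z\in\R^3,\ r>0,\ \sigma\in\Sp .
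$$
A collision keeps $z$ and $r$ and turns $\sigma$ through an angle $\theta$. Since the
particles are identical, we may take $\theta\le\pi/2$. Let $A_\theta G(\sigma)$ be the
mean of a function $G$ over the circle of points at angle $\theta$ from $\sigma$, and set
$$
\Delta_\theta:=\frac{A_\theta-I}{\sin^2\theta}\quad(0<\theta\le\pi/2),\qquad
\Delta_0:=\lim_{\theta\to0}\Delta_\theta=\tfrac14\Delta_{\Sp}.
$$
A \emph{collision law} is a measurable family $m=(m_r)_{r>0}$ of finite nonnegative
measures on $[0,\pi/2]$. The associated equation is
\begin{equation}\label{eq:main}
\partial_tf=\int_{\R^3}\GG_m(f\otimes f)\,dv_*,\qquad
\GG_m:=\int_{[0,\pi/2]}\Delta_\theta\,m_r(d\theta),
\end{equation}
where $\GG_m$ acts on the variable $\sigma$. The choice
$m_r(d\theta)=\frac12B(r,\theta)\sin^3\theta\,d\theta$ gives the Boltzmann equation
$$
\partial_tf=\int_{\R^3}\int_{\Sp}B(r,\theta)\,(f'f'_*-ff_*)\,d\sigma'\,dv_*,
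$$
with or without Grad's cutoff. Here and below the measure on $\Sp$ has mass one. The
choice $m_r=16\,r^\gamma\delta_0$ gives the Landau equation
$$
\partial_tf=\operatorname{div}\int_{\R^3}r^{\gamma+2}\,(I-\sigma\otimes\sigma)
\,(f_*\nabla f-f\,\nabla f_*)\,dv_* .
$$

Our only assumption concerns the \emph{momentum transfer}
$\Sigma(r):=m_r([0,\pi/2])$, which is $\int B\sin^2\theta\,d\sigma'$ for a Boltzmann
kernel. We fix $\gamma\in(0,2]$ and $\kappa\ge1$, and we denote by $\KK$ the set of all
laws such that
\begin{equation}\label{eq:K}
\kappa^{-1}r^\gamma\le\Sigma(r)\le\kappa\,(1+r^2),\qquad\forall\,r>0 .
\end{equation}
We endow $\KK$ with the distance
$$
\dist(m,\tilde m):=\int_0^\infty\|m_r-\tilde m_r\|_{(W^{1,\infty})'}\,e^{-r}\,dr,
$$
for which the grazing collision limit is an ordinary limit. A law is \emph{singular} if
its collision frequency $\int\sin^{-2}\theta\,m_r(d\theta)$ is infinite for a.e.\ $r$.
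The Landau law and all non-cutoff kernels are singular.

Let $\PP$ be the set of probability densities with $\int fv\,dv=0$,
$\int f|v|^2dv=3$ and
$$
H(f):=\int_{\R^3}f\log\frac fM\,dv<\infty,\qquad M(v):=(2\pi)^{-3/2}e^{-|v|^2/2}.
$$
We write $\lambda(m)$ for the spectral gap in $L^2(M)$ of the linearized operator, see
\eqref{eq:gap}. The linearized equation predicts that $H$ decays at the rate
$2\lambda(m)$.

\begin{theo}[rough version]\label{theo:rough}
(1) There exists $\lambda_0>0$, depending only on $\gamma$ and $\kappa$, such that for
every $m\in\KK$ the solutions of \eqref{eq:main} with $f_0\in\PP$ satisfy
\begin{equation}\label{eq:rough}
H(f_t)\le2\,e^{-\lambda_0t}H(f_0),\qquad\forall\,t\ge0 .
\end{equation}

(2) Let $m\in\KK$ be singular and $a<2\lambda(m)$. Then
$H(f_t)\le C\,e^{-at}H(f_0)$, with the same constant $C$ for all laws in a
neighbourhood of $m$ and all data below a given entropy level.
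\end{theo}

The precise statement, with the notion of solution, is Theorem~\ref{theo:main}. Decay in
$L^1$ follows from Pinsker's inequality $\|f-M\|_{L^1}^2\le2H(f)$.

Mischler and Tristani \cite{MT} obtained convergence rates that are uniform across the
discrete, fractional and classical Fokker--Planck equations; see \cite{CT,Tassi} for
later work on these linear models. They expected the same phenomenon for the nonlinear
cutoff Boltzmann, non-cutoff Boltzmann and Landau equations \cite[Section~1.3]{MT}.
Theorem~\ref{theo:rough} confirms this for hard potentials, and shows that the constants
see nothing of the model beyond \eqref{eq:K}.

For a fixed kernel of product form, exponential convergence with a quantitative rate was
proved by Mouhot \cite{Mouhot} with cutoff (see also \cite{GMM,LM}), by Tristani
\cite{Tristani} for moderate angular singularities, and by Carrapatoso \cite{Carr} for
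the Landau equation. The strategy of \cite{Mouhot,Tristani,Carr} is to combine a spectral
estimate in a large space with the algebraic decay of \cite{DV,Villani}. It relies on the
regularity theory of the model at hand. Estimates that survive the grazing limit are
known for the linearized gap \cite{BM} and for small perturbations of $M$ \cite{DHYZ}.

Exponential decay of $H$ is called the weak semigroup form of Cercignani's conjecture in
\cite{DMV}. The conjecture itself, a linear lower bound for the entropy production in
terms of $H$, fails for hard spheres \cite{BC}, so \eqref{eq:rough} needs a prefactor.
The closest recent work is that of Wang and Li \cite{WL}. For power-law product kernels
with angular singularity of order $\nu$, they prove Cercignani's inequality on entropy
sublevels when $\gamma+\nu\ge2$, and otherwise under an exponential moment of sharp
order. They also follow their inequalities along grazing families and treat some
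speed-dependent angular ranges. Theorem~\ref{theo:rough} requires no condition on the
angular law and no tail condition on the data, and its second part identifies the rate.

\subsection{Method of proof}
The difficulty is that \eqref{eq:K} provides no smoothing effect, no cancellation lemma
and no splitting into gain and loss terms. We use only the $H$ theorem and the weak
formulation tested against functions of the energy $E=|v|^2/2$.

We first prove an entropy inequality on the sphere for a single deflection angle, with
constants independent of that angle. By integration it applies to every law.

The entropy production then controls the Hellinger distance from $f$ to $M$. The entropy
can be much larger than the square of this distance for two reasons. One is the presence
of high narrow peaks of $f$. These are also controlled by the entropy production, thanks
to the Strichartz inequality. The other is the presence of particles with energy above
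$L=\log(1/H)$, and this is the mechanism of the counterexamples to Cercignani's
conjecture.

These particles are removed by the dynamics. We prove a Povzner inequality for the
function $(E-R)_+^p$ whose error is of order $R^3$, \emph{whatever the power $p$}. Taking
$p$ large shows that, after a fixed time, the energies above $L+2L^{\gamma/4}$ carry a
negligible part of the initial entropy. In the remaining window, the speed of a particle
contributes $O(L^{\gamma/4})$ to the entropy, while the particle produces entropy at a
rate at least of order $L^{\gamma/2}$. Hence $H$ is halved in a universal time.

\subsection{Comments and possible extensions}
\mbox{}

\noindent{\sl Examples.} For suitable $\gamma$ and $\kappa$, condition \eqref{eq:K} holds
for hard spheres, for hard inverse power laws with any nontrivial angular truncation, and
for collisions through one fixed angle. It also allows kernels that are far from
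products, such as that of the Lennard-Jones potential, with its rainbow and orbiting
singularities. In that case the classical small-angle formula gives
$\Sigma(r)\approx r^{1/3}+r^{2/3}$, and the law is singular.

\smallskip\noindent{\sl Range of $\gamma$.} Estimate \eqref{eq:rough} is false for
$\gamma=0$, since for a constant kernel the relaxation of data in $\PP$ can be
arbitrarily slow \cite[Section~2.1]{DMV}. Soft and Coulomb potentials are not considered
here.

\smallskip\noindent{\sl Constants.} We do not compute $\lambda_0$, and one step of its
construction (Section~\ref{sub:far}) uses compactness. The second part of the theorem
also uses compactness, and we do not reach the endpoint $a=2\lambda(m)$.

\smallskip\noindent{\sl Solutions.} We do not address uniqueness under \eqref{eq:K}. The
estimates hold for all weak solutions which obey the $H$ theorem and have moments at
positive times, and for all limits of such solutions. We construct a solution in this
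class for every law and every datum in $\PP$ with a finite fourth moment.

\subsection{Outline of the paper}
Section~\ref{sec:sphere} contains the inequality on the sphere.
Section~\ref{sec:static} compares entropy and entropy production at a fixed time.
Section~\ref{sec:tail} deals with fast particles. In Section~\ref{sec:main} we prove the
main theorem and apply it to the grazing collision limit.

\subsection{Notations}
We have $dv\,dv_*=d\sigma\,d\Omega$ with $d\Omega:=4\pi r^2dr\,dz$. We write
$F:=f\otimes f$, $E:=|v|^2/2$ and $E_*:=|v_*|^2/2$. The product $MM_*$ does not depend on
$\sigma$. We denote by $\Pi_\ell$ the projection, in the variable $\sigma$, onto
spherical harmonics of degree $\ell$, and $\Pi_{\ge N}:=\sum_{\ell\ge N}\Pi_\ell$. Thus
$\Pi_0$ is the mean in $\sigma$.

The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(M\,dv)$ or
$L^2(MM_*\,dv\,dv_*)$, while $\|\cdot\|_p$ is the unweighted $L^p$ norm. In $L^2(M)$,
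$\mathsf p$ is the orthogonal projection onto the span of $1,v_1,v_2,v_3,|v|^2$. Positive
constants $c,C$ depend only on $\gamma$, $\kappa$ and their subscripts, unless stated
otherwise.

\section{From a single deflection angle to uniform scattering}\label{sec:sphere}

For $0\le G\in L^1(\Sp)$ let $\Ent(G):=\int G\log(G/\Pi_0G)\,d\sigma$, and let $\Var$
denote the variance on $\Sp$. With $\pi_\theta$ the uniform probability on pairs
$(\sigma,\sigma')$ at angle $\theta$, we define in $[0,\infty]$
$$
I_\theta(G):=\frac1{2\sin^2\theta}\int\big(G(\sigma)-G(\sigma')\big)
\log\frac{G(\sigma)}{G(\sigma')}\,d\pi_\theta,\qquad
I_0(G):=\int|\nabla\sqrt G|^2\,d\sigma .
$$
For smooth positive $G$ this equals $-\int G\,\Delta_\theta\log G$. Replacing $G$ by its
maximum or its minimum with a constant does not increase $I_\theta$. The entropy
production of \eqref{eq:main} is
$$
D_m(f):=\frac12\iint I_\theta(F)\,m_r(d\theta)\,d\Omega .
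$$

\begin{theo}\label{theo:sphere}
For each integer $N\ge1$ there is $C_N$ such that, for all $\theta\in[0,\pi/2]$ and
$0\le G\in L^1(\Sp)$,
\begin{equation}\label{eq:superLSI}
\Ent(G)\le4\max(N^{-2},\sin^2\theta)\,I_\theta(G)+C_N\Var(\sqrt G).
\end{equation}
Moreover $\Ent(G)\le C\,I_\theta(G)$ with an absolute constant $C$.
\end{theo}

\subsection{Uniform bounds on the eigenvalues}
On harmonics of degree $\ell$, the operator $A_\theta$ is the multiplication by the
Legendre polynomial $P_\ell(\cos\theta)$. The eigenvalues of $-\Delta_\theta$ are
therefore
$$
\omega_\ell(\theta):=\frac{1-P_\ell(\cos\theta)}{\sin^2\theta},\qquad
\omega_\ell(0):=\frac{\ell(\ell+1)}4 .
$$

\begin{lem}\label{lem:Legendre}
For $\ell\ge1$ and $\theta\in[0,\pi/2]$,
$$
|P_\ell(\cos\theta)|^4\le\big(1+\tfrac12\ell^2\sin^2\theta\big)^{-1},\qquad
\omega_\ell(\theta)\ge c\,\min(\ell^2,\sin^{-2}\theta).
$$
\end{lem}

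\begin{proof}
Let $x:=\ell\sin\theta$. If $x\ge1$, the first bound follows from Bernstein's inequality
$P_\ell(\cos\theta)^2\le2/(\pi x)$, see \cite[Theorem~7.3.3]{Szego}. If $x\le1$, then
$\ell\theta\le\pi/2$. We use the classical expansion
$P_\ell(\cos\theta)=\sum_{|k|\le\ell}a_k\cos k\theta$ with $a_k\ge0$. Expanding at
$\theta=0$ gives $\sum a_k=1$ and $\sum k^2a_k=\ell(\ell+1)/2$. Since
$0\le\cos y\le1-4y^2/\pi^2$ for $|y|\le\pi/2$, we obtain
$0\le P_\ell(\cos\theta)\le e^{-2x^2/\pi^2}$, which suffices. The second bound is a
consequence of the first.
\end{proof}

The inequality $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$ now gives
\begin{equation}\label{eq:Ihell}
I_\theta(G)\ge4\sum_{\ell\ge1}\omega_\ell(\theta)\,\|\Pi_\ell\sqrt G\|_2^2
\ge c\,\Var(\sqrt G).
\end{equation}

\subsection{Proof of Theorem~\ref{theo:sphere}}
We adapt to one step of a random walk a known way of proving logarithmic Sobolev
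inequalities: complex interpolation, as in \cite{DSC}, followed by the usual tightening
argument \cite{BGL}. Assume first that $\theta>0$, that $\log G$ is bounded and, by
homogeneity, that $\int G=1$. Set
$$
p_\ell:=P_\ell(\cos\theta),\qquad n:=4\max\big(1,(N\sin\theta)^{-2}\big),\qquad
q:=\frac{2n}{n-1}.
$$

\noindent{\sl Step 1.} By Lemma~\ref{lem:Legendre} and Bernoulli's inequality,
$$
|p_\ell|^{2n}\le\big(1+\tfrac n8\ell^2\sin^2\theta\big)^{-2}
\le\big(1+\ell^2/(2N^2)\big)^{-2}.
$$
Hence $\sum_\ell(2\ell+1)|p_\ell|^{2n}\le K_N$, where $K_N\ge1$ depends only on $N$.
Consider $T_\zeta:=\sum\operatorname{sign}(p_\ell)|p_\ell|^\zeta\,\Pi_\ell$, the sum
running over $\ell\ge1$ with $p_\ell\ne0$. For $\Re\zeta=0$ it is a contraction of $L^2$.
For $\Re\zeta=n$ it maps $L^2$ to $L^\infty$ with norm at most $K_N^{1/2}$. Stein's
interpolation theorem \cite{Stein} at $\zeta=1$ yields
$$
\|A_\theta g-\Pi_0g\|_q^2\le K_N^{1/n}\Var(g),\qquad g:=\sqrt G .
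$$

\noindent{\sl Step 2.} Let $Y:=A_\theta g-\Pi_0g$. The function
$s\mapsto\|\Pi_0g+sY\|_q^2$ has zero derivative at $0$. By H\"older's inequality its
second derivative is at most $2(q-1)\|Y\|_q^2$. As $(\Pi_0g)^2=1-\Var(g)$, we get
$$
\|A_\theta g\|_q^2\le1+\Big(\frac{n+1}{n-1}K_N^{1/n}-1\Big)\Var(g)
\le1+\frac{C_N}n\Var(g).
$$

\noindent{\sl Step 3.} By Jensen's inequality and
$\int G\varphi\le\Ent(G)+\log\int e^\varphi$,
$$
\int G\,A_\theta\log G\le\frac2q\int G\log(A_\theta g)^q
\le\Big(1-\frac1n\Big)\Ent(G)+\log\|A_\theta g\|_q^2 .
$$
The left side equals $\Ent(G)-\sin^2\theta\,I_\theta(G)$. Multiplying by $n$ and using
Step~2 gives \eqref{eq:superLSI}.

The case $\theta=0$ follows by letting $\theta\to0$ for smooth positive $G$, and then by
regularizing $\sqrt G$ with the heat flow. The boundedness of $\log G$ is removed by
truncating $G$ between $1/k$ and $k$. The last assertion follows from the case $N=1$ and
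\eqref{eq:Ihell}. \qed

\subsection{Consequences for the entropy production}
For $m\in\KK$ we set
$$
\omega_\ell^m(r):=\int\omega_\ell(\theta)\,m_r(d\theta),\qquad
\nu_N^m(r):=\int\min(N^2,\sin^{-2}\theta)\,m_r(d\theta)\ \ge\kappa^{-1}r^\gamma .
$$
Lemma~\ref{lem:Legendre} and \eqref{eq:Ihell} give, for all $N\ge1$,
\begin{equation}\label{eq:Dhell}
D_m(f)\ge2\sum_{\ell\ge1}\iint\omega_\ell^m\,|\Pi_\ell\sqrt F|^2\,dv\,dv_*
\ge c\iint\nu_N^m\,|\Pi_{\ge N}\sqrt F|^2\,dv\,dv_* .
\end{equation}
For $G=F$ or $G=\max(F,16MM_*)$ we have $I_\theta(G)\le I_\theta(F)$, so that
\begin{align}
\int_{r\ge1}\Ent(G)\,d\Omega&\le C\,D_m(f),\label{eq:Dent}\\
\int_{\nu_N^m(r)\ge1/\eps}\Ent(G)\,d\Omega
&\le8\eps\,D_m(f)+C_N\int\Var(\sqrt G)\,d\Omega .\label{eq:Dsuper}
\end{align}
The second bound comes from integrating \eqref{eq:superLSI} against
$\min(N^2,\sin^{-2}\theta)\,m_r(d\theta)$. Finally, the Dirichlet form of the
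linearized operator and its spectral gap are
\begin{equation}\label{eq:gap}
\EE_m(w):=\frac12\sum_{\ell\ge1}\big\|\sqrt{\omega_\ell^m}\;\Pi_\ell(w+w_*)\big\|^2,
\qquad\lambda(m):=\inf_{\mathsf pw=0,\ \|w\|=1}\EE_m(w).
\end{equation}
For a Boltzmann kernel, $\EE_m(w)$ is the usual expression
$\frac14\int B\,(w'+w'_*-w-w_*)^2MM_*$.

\section{From entropy production to relative entropy}\label{sec:static}

For $K\ge1$ and $0<h\le e^{-1}$, let $\PP_{K,h}$ be the set of $f\in\PP$ such that, with
$L:=\log(1/h)$,
\begin{equation}\label{eq:PKh}
H(f)\le h,\qquad\int f\,|v|^8\le K,\qquad
\int f\,\big(E-L-2L^{\gamma/4}\big)_+\le\frac{Kh}L .
\end{equation}

\begin{theo}\label{theo:static}
Let $K\ge1$.

(1) For any $h_0>0$, we have $D_m(f)\ge c_{K,h_0}H(f)$ for all $m\in\KK$ and all
$f\in\PP$ with $\int f|v|^8\le K$ and $H(f)\ge h_0$.

(2) There is $h_0=h_0(\gamma,\kappa,K)>0$ such that $D_m(f)\ge c\,(H(f)-h/4)$ for all
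$m\in\KK$, $h\le h_0$ and $f\in\PP_{K,h}$.

(3) Let $m\in\KK$ be singular and $\eta>0$. There are $\eps_0,h_0>0$ such that
$$
D_{\tilde m}(f)\ge2\lambda(m)\,\big(H(f)-\eta h\big)
$$
for all $\tilde m\in\KK$ with $\dist(\tilde m,m)<\eps_0$, all $h\le h_0$ and all
$f\in\PP_{K,h}$.
\end{theo}

Throughout the section we associate to $f\in\PP$ the quantities
$$
u:=\frac fM,\quad w:=\sqrt u-1,\quad\delta:=\|w\|,\quad b:=f\one_{u>4},\quad
\beta:=\int b,\quad G:=\max(F,16MM_*).
$$
With $\Phi(u):=u\log u-u+1\ge w^2$, we have $H(f)=\int\Phi(u)M$. Moreover $u\le4w^2$ when
$u>4$, and $\Phi(u)\le Cw^2$ when $u\le4$. Hence
\begin{equation}\label{eq:basic}
\beta\le4\delta^2\le4H(f),\qquad H(f)\le C\delta^2+\int b\log u .
\end{equation}
Since $uu_*>16$ forces $u>4$ or $u_*>4$, we also have
\begin{equation}\label{eq:G}
F\le G\le16MM_*+b\otimes f+f\otimes b .
\end{equation}

\subsection{Spherical means of tensor products}

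\begin{lem}\label{lem:linear}
For $g\in L^2(M)$ write $W:=g+g_*$.

(i) For each $\ell$, the map $g\mapsto\Pi_\ell(g\otimes1)$ is compact from $L^2(M)$ to
$L^2(MM_*)$.

(ii) For any measurable $Z\subset(0,\infty)$, we have
$\|\one_{r\in Z}W\|^2\le C|Z|\,\|g\|^2$.

(iii) There is an absolute $r_0>0$ such that
$\|g-\mathsf pg\|\le C\,\|\one_{r\ge r_0}\Pi_{\ge1}W\|$.
\end{lem}

\begin{proof}
Let $Tg:=\Pi_0(g\otimes1)$. Then $T^*Tg(v)=\iint g(v')M_*\,d\sigma'dv_*$. By the classical
diagonalization for Maxwell molecules (see \cite{Bobylev}), the Burnett functions of
indices $(j,l)$ form an orthogonal basis of eigenfunctions of this operator, with
eigenvalues
$$
k_{j,l}=2\int_0^1x^{2j+l+1}P_l(x)\,dx,\qquad|k_{j,l}|\le\frac2{2j+l+2}.
$$
So $T$ is compact. The kernel of $\Pi_\ell$ is bounded by $2\ell+1$, so the operator
$g\mapsto\Pi_\ell(g\otimes1)+(2\ell+1)Tg$ lies between $0$ and $2(2\ell+1)T$ for the
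pointwise order. A positive operator between $L^2$ spaces that is dominated by a compact
operator is compact \cite{DF}. This proves (i).

The integral of $M$ over a sphere of $\R^3$, for the surface measure, is bounded
uniformly in the centre and the radius. Hence
\begin{equation}\label{eq:shell}
\sup_v\int\one_{|v-v_*|\in Z}\,M_*\,dv_*\le C|Z|,
\end{equation}
which gives (ii).

For (iii) we may assume $\mathsf pg=0$, since $\Pi_{\ge1}W=0$ for collision invariants.
The remaining eigenvalues are $k_{0,2}=1/4$ and those with $2j+l\ge3$, so they are at
most $2/5$. Therefore
$\|\Pi_{\ge1}W\|^2=2\|g\|^2-4\|Tg\|^2\ge\frac25\|g\|^2$. We conclude by (ii) with
$Z=(0,r_0)$ and $r_0$ small.
\end{proof}

By (iii), and by testing \eqref{eq:gap} with $v_1v_2$, we have $c\le\lambda(m)\le C$ on
$\KK$.

The next lemma says that a tensor product cannot concentrate along collision spheres. The
link between these spheres and the Strichartz inequality is well known, see for instance
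\cite{Foschi}.

\begin{lem}\label{lem:Strichartz}
Let $g_1,g_2\ge0$, let $\Gamma(v,v_*)\ge0$ be independent of $\sigma$, and let $\mu>0$.
Assume $\int g_1\le\mu$, $\int g_2\le1$ and $\iint\Gamma\le2\mu$. Then
$P:=g_1\otimes g_2$ satisfies
$$
\iint_{r\ge1}P\,\log^+\frac{\Gamma}{\mu^{1/6}P^{5/6}}\,dv\,dv_*\le C\mu .
$$
\end{lem}

\begin{proof}
Let $U\varphi(x,t):=\int e^{i(x\cdot v+t|v|^2)}\varphi(v)\,dv$. The Strichartz inequality
\cite{Strichartz} states that $\|U\varphi\|_{L^{10/3}(\R^4)}\le C\|\varphi\|_2$.
Interpolating with $\|U\varphi\|_\infty\le\|\varphi\|_1$, we get
$\|U\varphi\|_4\le C\|\varphi\|_{12/7}$.

The product $U\varphi_1\,U\varphi_2$ is the Fourier transform of the image of
$\varphi_1\otimes\varphi_2\,dv\,dv_*$ under the map $(\xi,\tau)=(2z,2|z|^2+r^2/2)$. Since
$d\xi\,d\tau=8r\,dr\,dz$, this image has density
$\frac\pi2\,r\,\Pi_0(\varphi_1\otimes\varphi_2)$. Plancherel's theorem gives
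$$
\|r^{1/2}\,\Pi_0(\varphi_1\otimes\varphi_2)\|_2
\le C\,\|\varphi_1\|_{12/7}\|\varphi_2\|_{12/7}.
$$
We take $\varphi_j=g_j^{7/12}$ and use $\log^+x\le2\sqrt x$. The integral in the
statement is at most
$$
2\mu^{-1/12}\iint_{r\ge1}\Gamma^{1/2}\,\Pi_0(P^{7/12})
\le C\mu^{-1/12}\mu^{1/2}\mu^{7/12}=C\mu .\qedhere
$$
\end{proof}

\subsection{Uniform control of the peaks}

\begin{lem}\label{lem:large}
If $m\in\KK$, $f\in\PP$ and $\int f|v|^8\le K$, then $H(f)\le C_K(1+D_m(f))$.
\end{lem}

\begin{proof}
Let $\Gamma:=\Pi_0F$. Where $F>0$,
$$
\tfrac16\log^+F\le\log^+(F/\Gamma)+\log^+(\Gamma/F^{5/6}).
$$
Since $\int F\log^+(F/\Gamma)\,d\sigma\le\Ent(F)+\Gamma$, estimate \eqref{eq:Dent} and
Lemma~\ref{lem:Strichartz} with $\mu=1$ give
$\iint_{r\ge1}F\log^+F\le C(1+D_m(f))$. For every $v$ we have
$\int f_*r^2dv_*=3+|v|^2$, so that
$$
2+|v|^2\le\int_{r\ge1}f_*\,r^2\,dv_*
\le C_K(1+|v|^2)\Big(\int_{r\ge1}f_*\,dv_*\Big)^{1/2}.
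$$
Thus $\int_{r\ge1}f_*\,dv_*\ge c_K$. Now $\log^+f\le\log^+F+\log^-f_*$, and
$\int f\log^-f\le C$ by the energy bound. Hence $\int f\log^+f\le C_K(1+D_m(f))$, and the
lemma follows.
\end{proof}

Close to equilibrium, we take the collision partners in the set
$$
\BB:=\{v_*:\ |v_*|\le2,\ u(v_*)\ge1/2\},
$$
on which $f\ge c$. Its complement in the ball of radius $2$ has measure at most
$C\delta^2$. By \eqref{eq:shell}, there is an absolute $\delta_0>0$ such that, if
$\delta\le\delta_0$ and $|Z|\le\delta_0$,
\begin{equation}\label{eq:partners}
\big|\{v_*\in\BB:\ r\ge1,\ r\notin Z\}\big|\ge1,\qquad\forall\,v\in\R^3 .
\end{equation}
We set $S_Z:=\int_{r\ge1,\,r\notin Z}\Ent(G)\,d\Omega$. By \eqref{eq:Dent},
$S_Z\le CD_m(f)$.

\begin{lem}\label{lem:peaks}
If $\delta\le\delta_0$ and $|Z|\le\delta_0$, then
$$
\int b\log u\le C\,(S_Z+\beta)+\int b\,\log(1+\beta/M).
$$
\end{lem}

\begin{proof}
We may assume $\beta>0$. Write $\bar G:=\Pi_0G=16MM_*+\Gamma$. By \eqref{eq:G},
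$\iint\Gamma\le2\beta$. Let $P:=b\otimes(f\one_\BB)$, so that $P\le G$. The function
$x\mapsto x\log(x/\bar G)-x+\bar G$ is nonnegative, and it is increasing for
$x\ge\bar G$. Therefore
$$
P\log^+(P/\bar G)\le G\log(G/\bar G)-G+\bar G+P,
$$
and after integration
\begin{equation}\label{eq:PG}
\iint_{r\ge1,\,r\notin Z}P\log^+(P/\bar G)\le S_Z+\beta .
\end{equation}
We claim that, where $P>0$,
\begin{equation}\label{eq:dicho}
\frac16\log^+\frac{f(v)}{M(v)+\beta}\le\log^+\frac P{\bar G}
+\log^+\frac\Gamma{\beta^{1/6}P^{5/6}}+C .
\end{equation}
Indeed, if $\Gamma\le16MM_*$, then $P/\bar G\ge u/64$. Otherwise $\bar G\le2\Gamma$, and
the product of the two ratios on the right is at least
$\frac12(P/\beta)^{1/6}\ge c\,(f(v)/\beta)^{1/6}$.

We multiply \eqref{eq:dicho} by $P$ and integrate over $\{r\ge1,\ r\notin Z\}$. Using
\eqref{eq:partners} on the left, and \eqref{eq:PG} and Lemma~\ref{lem:Strichartz} on the
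right, we find
$$
\int b\,\log^+\frac f{M+\beta}\le C\,(S_Z+\beta).
$$
It remains to write $u=\frac f{M+\beta}\,(1+\beta/M)$.
\end{proof}

\subsection{Far from equilibrium}\label{sub:far}
The study of $\sqrt f\otimes\sqrt f$ by compactness, first at a fixed distance from
equilibrium and then after rescaling, also appears in \cite[Section~2]{WL}.

\begin{proof}[Proof of part (1) in Theorem~\ref{theo:static}]
If the statement fails, there are $m^n\in\KK$ and $f_n\in\PP$ with
$\int f_n|v|^8\le K$, $H(f_n)\ge h_0$ and $D_n:=D_{m^n}(f_n)=o(H(f_n))$. By
Lemma~\ref{lem:large}, $H(f_n)$ is bounded, so $D_n\to0$. Along a subsequence,
$\phi_n:=\sqrt{u_n}$ converges weakly in $L^2(M)$ to some $\phi$.

We have $\|\Pi_{\ge1}(\phi_n\otimes\phi_n)\|\to0$. Indeed, for any $\rho>0$ the region
$r\ge\rho$ is controlled by \eqref{eq:Dhell}. The region $r<\rho$ contributes at most
$\iint_{r<\rho}F_n$ to the squared norm, and this is small with $\rho$, uniformly in $n$,
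by the entropy bound.

Let $\psi_n:=\phi_n-\phi$. By Lemma~\ref{lem:linear}(i), $\Pi_0(\psi_n\otimes1)\to0$
strongly. Splitting $I=\Pi_0+\Pi_{\ge1}$, we deduce
$$
\langle\phi_n,\psi_n\rangle\,\langle\phi_n,1\rangle
=\langle\phi_n\otimes\phi_n,\psi_n\otimes1\rangle\to0 .
$$
Jensen's inequality gives $\langle\phi_n,1\rangle\ge e^{-H(f_n)/2}$. Hence
$\|\psi_n\|^2=\langle\phi_n,\psi_n\rangle-\langle\phi,\psi_n\rangle\to0$.

The limit $f=\phi^2M$ has the mass, momentum and energy of $M$, and $f\otimes f$ does not
depend on $\sigma$. By the classical characterization of Maxwellians (a proof is given in
\cite[Section~2.3]{WL}), $f=M$. So $\delta_n\to0$. Now \eqref{eq:basic} and
Lemma~\ref{lem:peaks} with $Z=\emptyset$ give
$$
H(f_n)\le C(\delta_n^2+D_n)+C\int b_n(1+E)\le C(\delta_n^2+D_n)+C_K\beta_n^{1/2}\to0,
$$
which is a contradiction.
\end{proof}

\subsection{Close to equilibrium}

\begin{lem}\label{lem:near}
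There is $h_1=h_1(\gamma,\kappa,K)>0$ with the following property. For $m\in\KK$,
$h\le h_1$, $f\in\PP_{K,h}$ and $|Z|\le\delta_0$, writing $D:=D_m(f)$, we have
\begin{gather}
\|\mathsf pw\|\le C_K\delta^{3/2},\qquad\delta^2\le C\,D,\label{eq:hell}\\
\int b\log u\le C\,(S_Z+\beta)+C_KL^{-\gamma/4}(D+h).\label{eq:blogu}
\end{gather}
\end{lem}

\begin{proof}
Recall that $\delta^2\le h$. We take $h_1$ so small that $\delta\le\delta_0$ and
$L\ge25$.

\noindent{\sl Step 1.} For a collision invariant $\varphi$, we have
$\int(2w+w^2)\varphi M=0$. Since $w^2M\le f+M$, H\"older's inequality gives
$$
\|\mathsf pw\|\le C\int w^2(1+|v|^2)M\le C_K\delta^{3/2}.
$$
Next, $\sqrt{uu_*}=1+(w+w_*)+ww_*$ and $\|ww_*\|=\delta^2$. By
Lemma~\ref{lem:linear}(iii) and \eqref{eq:Dhell} with $N=1$,
$$
\delta\le C_K\delta^{3/2}+C\delta^2+C\sqrt D .
$$
This proves \eqref{eq:hell} for $h_1$ small.

\noindent{\sl Step 2.} We show that
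\begin{equation}\label{eq:fast}
\int_{E>L}b\le C\,L^{-\gamma/2}(D+h).
\end{equation}
Let $g:=\sqrt b\,\one_{E>L}$, $X:=g\otimes\one_\BB$ and $Y:=\sqrt F-\sqrt{MM_*}$, so that
$\|Y\|_2\le2\delta$. Where $X>0$ we have $F\ge2MM_*$, hence $Y\ge cg$, and also
$r\ge\sqrt{2L}-2\ge\sqrt L$. Therefore
$$
c\,\|g\|_2^2\le\iint XY=\iint X\,\Pi_{\ge1}\sqrt F+\iint Y\,\Pi_0X .
$$
By \eqref{eq:Dhell}, the first term is at most $CL^{-\gamma/4}\sqrt D\,\|g\|_2$. When
$\sigma$ varies, $v_*$ describes a sphere of radius $r/2$, so
$\Pi_0(1\otimes\one_\BB)\le Cr^{-2}$. The Cauchy--Schwarz inequality then gives
$(\Pi_0X)^2\le CL^{-1}\Pi_0(X^2)$, so the second term is at most
$C\delta L^{-1/2}\|g\|_2$. As $\gamma\le2$, \eqref{eq:fast} follows.

\noindent{\sl Step 3.} Since $\beta\le4e^{-L}$,
$$
\log(1+\beta/M)\le C+(E-L)_+\le C+2L^{\gamma/4}\one_{E>L}+(E-L-2L^{\gamma/4})_+ .
$$
We insert this in Lemma~\ref{lem:peaks} and use \eqref{eq:fast} and \eqref{eq:PKh}.
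\end{proof}

\begin{proof}[Proof of part (2) in Theorem~\ref{theo:static}]
Lemma~\ref{lem:near} with $Z=\emptyset$, together with \eqref{eq:basic} and
\eqref{eq:Dent}, gives $H(f)\le CD+C_KL^{-\gamma/4}(D+h)$. It suffices to choose
$h_0\le h_1$ such that $C_KL^{-\gamma/4}\le1/4$ for $h\le h_0$.
\end{proof}

\subsection{The spectral constant}

\begin{proof}[Proof of part (3) in Theorem~\ref{theo:static}]
If the statement fails, there are $m^n\to m$ in $\KK$, $h_n\to0$ and
$f_n\in\PP_{K,h_n}$ such that
\begin{equation}\label{eq:contra}
D_n:=D_{m^n}(f_n)<2\lambda(m)\,\big(H(f_n)-\eta h_n\big).
\end{equation}
In particular $D_n\le Ch_n$. We pass to a subsequence along which $m_r^n\to m_r$ weakly
for a.e.\ $r$, and $g_n:=w_n/\sqrt{h_n}$ converges weakly in $L^2(M)$ to some $g$. By
\eqref{eq:hell}, $\mathsf pg=0$. With $W_n:=g_n+g_{n*}$, we have in $L^2(MM_*)$
\begin{equation}\label{eq:lin}
h_n^{-1/2}\big(\sqrt{u_nu_{n*}}-1\big)=W_n+o(1).
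\end{equation}

\noindent{\sl Step 1. Strong convergence.} Fix $\eps\in(0,\delta_0)$. The sets
$\{\nu_N^m\le1/\eps\}$ are bounded, and they decrease to a null set as $N\to\infty$
because $m$ is singular. Choose $N$ such that this set has measure less than $\eps$. The
sets $Z_n:=\{\nu_N^{m^n}<1/\eps\}$ lie in a fixed bounded interval, and
$\nu_N^{m^n}\to\nu_N^m$ a.e. Hence $|Z_n|\le\eps$ for large $n$.

We use \eqref{eq:Dhell} and \eqref{eq:lin} for $r\notin Z_n$, and
Lemma~\ref{lem:linear}(ii) for $r\in Z_n$. This gives
$\limsup_n\|\Pi_{\ge N}W_n\|^2\le C\eps$. For each $\ell<N$, the sequence $\Pi_\ell W_n$
converges strongly by Lemma~\ref{lem:linear}(i). Since $\eps$ is arbitrary, $W_n$
converges strongly. As $\|\varphi+\varphi_*\|^2\ge2\|\varphi\|^2$ for all $\varphi$, we
conclude that $g_n\to g$ in $L^2(M)$.

\noindent{\sl Step 2. Limit of the entropy.} The sequence $g_n^2$ is now uniformly
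integrable for $M\,dv$, and $w_n\to0$ in measure. The ratio $\Phi(u)/w^2$ is bounded for
$u\le4$ and tends to $2$ as $w\to0$. Consequently
$$
\frac{\beta_n}{h_n}\le4\int_{w_n>1}g_n^2M\to0,\qquad
\frac1{h_n}\int_{u_n\le4}\Phi(u_n)M\to2\|g\|^2 .
$$
By \eqref{eq:G},
$\int\Var(\sqrt{G_n})\,d\Omega\le\iint(G_n-16MM_*)\le2\beta_n$. With $\eps$, $N$ and
$Z_n$ as in Step~1, estimate \eqref{eq:Dsuper} yields
$$
S_{Z_n}\le8\eps D_n+2C_N\beta_n\le C\eps h_n+o(h_n).
$$
By \eqref{eq:blogu}, the same bound holds for $\int b_n\log u_n$. Since $\eps$ is
arbitrary, $H(f_n)/h_n\to2\|g\|^2$.

\noindent{\sl Step 3. Limit of the production.} For each $\ell$,
$\omega_\ell^{m^n}\to\omega_\ell^m$ a.e. The first inequality in \eqref{eq:Dhell},
\eqref{eq:lin} and Fatou's lemma give
$$
\liminf_n\frac{D_n}{h_n}\ge4\,\EE_m(g)\ge4\lambda(m)\|g\|^2
=2\lambda(m)\lim_n\frac{H(f_n)}{h_n}.
$$
This contradicts \eqref{eq:contra}.
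\end{proof}

\section{From small entropy to thin tails}\label{sec:tail}

For $G\in C^2(\Sp)$, Taylor's formula shows that $\Delta_\theta G$ is continuous in
$\theta\in[0,\pi/2]$ and that
\begin{equation}\label{eq:Taylor}
|\Delta_\theta G|\le C\,\|\nabla^2G\|_{L^\infty(\Sp)} .
\end{equation}
A \emph{weak solution} of \eqref{eq:main} is a curve $(f_t)_{t\ge0}$ in $\PP$, continuous
for the weak topology of $L^1$, whose moments of all orders are locally bounded on
$(0,\infty)$, and such that
\begin{equation}\label{eq:weak}
\frac d{dt}\int f_t\,\varphi=\frac12\iint F_t\;\GG_m(\varphi+\varphi_*)\,dv\,dv_*
\qquad\text{in }\mathcal D'(0,\infty)
\end{equation}
for every $\varphi\in C^2(\R^3)$ with polynomially bounded second derivatives. It is an
\emph{entropy solution} if in addition
\begin{equation}\label{eq:Htheo}
H(f_t)+\int_s^tD_m(f_{t'})\,dt'\le H(f_s),\qquad\forall\,0\le s\le t .
\end{equation}

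\begin{theo}\label{theo:tail}
There is $K=K(\gamma,\kappa)$ such that every entropy solution, for any law in $\KK$,
satisfies $\int f_t|v|^8\le K$ for $t\ge1$. If moreover $H(f_0)\le h\le e^{-1}$, then
$f_t\in\PP_{K,h}$ for all $t\ge2$.
\end{theo}

\subsection{A Povzner inequality with a threshold}
For $R=0$ the next lemma is a form of Povzner's inequality \cite{Povzner}. What matters
here is that the power of $R$ does not depend on $p$.

\begin{lem}\label{lem:Povzner}
Let $p\ge30$, $R\ge0$, $\psi(x):=(x-R)_+^p$ and $\Psi:=\psi(E)+\psi(E_*)$. For
$m\in\KK$,
\begin{align*}
\GG_m\Psi\le{}&-c\,\big(E^{\gamma/2}\psi(E)+E_*^{\gamma/2}\psi(E_*)\big)\\
&+C_p\,(1+R)^3\,\big(1+\min(E,E_*)\big)^{p+1}\,\one_{E+E_*>R}.
\end{align*}
If only the upper bound in \eqref{eq:K} is assumed, this holds with $c=0$.
\end{lem}

\begin{proof}
By symmetry, let $E\ge E_*$. The total energy $\mathsf E:=E+E_*$ does not depend on
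$\sigma$, and $E=\frac12\mathsf E+\frac r2\,z\cdot\sigma$, with $r|z|\le\mathsf E$ and
$r^2\le4\mathsf E$.

\noindent{\sl Case 1: $E-R<4p\,(1+E_*)$.} By \eqref{eq:Taylor} and \eqref{eq:K},
$$
|\GG_m\Psi|+E^{\gamma/2}\psi(E)\le C_p\,(1+\mathsf E)^3(\mathsf E-R)_+^{p-2}.
$$
In this case $\mathsf E-R\le C_p(1+E_*)$ and $1+\mathsf E\le C_p(1+R)(1+E_*)$, which
gives the claim.

\noindent{\sl Case 2: $E-R\ge4p\,(1+E_*)$.} Then $E_*\le E/120$, so $r\ge\sqrt E$ and
$\Sigma(r)\ge\kappa^{-1}E^{\gamma/2}$. It is therefore enough to prove
\begin{equation}\label{eq:drift}
\Delta_\theta\Psi\le-\tfrac18\,\psi(E),
\end{equation}
and by continuity we may take $\theta>0$. Let $\tau:=\sin^2(\theta/2)\le1/2$, so that
$\sin^2\theta\le4\tau$. The energies after the collision satisfy
$$
E'-E=E_*-E'_*=-\tau\,(E-E_*)+\rho\sin\theta\cos\alpha,\qquad
\rho:=\tfrac12|v\times v_*|\le\sqrt{EE_*},
$$
where the azimuth $\alpha$ is uniformly distributed. We denote the mean over $\alpha$ by
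$\mathbf E$.

Consider the fast particle, and set $k:=p/(E-R)$. Since $(1+x)_+\le e^x$, we have
$\psi(E')\le\psi(E)\,e^{k(E'-E)}$. We use $\mathbf E\,e^{x\cos\alpha}\le e^{x^2/4}$,
$kE_*\le1/4$ and $kE\ge p$ to obtain
$$
\frac{\mathbf E\,\psi(E')}{\psi(E)}\le\exp\big(-k\tau\,(E-E_*-kEE_*)\big)
\le e^{-p\tau/2}\le1-\tau .
$$

Consider now the slow particle. Both $E_*$ and
$E'_*\le(\sqrt{E_*}+\sqrt{\tau E})^2$ are at most $2E/3$. The increment $E'_*-E_*$ has
mean at most $\tau E$, and mean square at most $\tau^2E^2+2\tau EE_*\le2\tau E^2$. By
Taylor's formula,
$$
\mathbf E\,\psi(E'_*)-\psi(E_*)\le\tau\,\big(E\,\psi'(2E/3)+E^2\psi''(2E/3)\big).
$$
The right side vanishes if $R\ge2E/3$. Otherwise $E\le3(E-R)$ and
$2E/3-R\le\frac23(E-R)$, so it is at most $9p^2(2/3)^{p-2}\,\tau\,\psi(E)$. For $p\ge30$
this is less than $\frac\tau2\psi(E)$.

Adding the two contributions gives $A_\theta\Psi-\Psi\le-\frac\tau2\psi(E)$, whence
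\eqref{eq:drift}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:tail}}
\noindent{\sl Step 1. Moments.} We take $R=0$ and use
$(1+\min(E,E_*))^{p+1}\le(1+E)^p(1+E_*)$. By \eqref{eq:weak} and Jensen's inequality,
$y_p:=\int f_tE^p$ satisfies
\begin{equation}\label{eq:momODE}
y_p'\le-c\,y_p^{1+\gamma/(2p)}+C_p(1+y_p)\qquad\text{on }(0,\infty).
\end{equation}
Since the negative term is superlinear,
\begin{equation}\label{eq:mom}
\int f_t\,E^p\le C_{p,t_0},\qquad\forall\,t\ge t_0>0 .
\end{equation}

\noindent{\sl Step 2. Two consequences of $H(f_t)\le h$.} Let $t\ge1$ and set
$$
L:=\log(1/h),\qquad s:=L^{\gamma/4},\qquad R:=L+s\le2L,\qquad
p:=\max(30,1+16/\gamma).
$$
As $e^{-s}$ decays faster than any power of $L$, we have $R^{p+3}e^{-R}\le Ch$. By
\eqref{eq:G}, \eqref{eq:basic} and \eqref{eq:mom},
\begin{multline}\label{eq:source}
\iint F_t\,\big(1+\min(E,E_*)\big)^{p+1}\one_{E+E_*>R}\\
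\le16\iint_{E+E_*>R}MM_*\,(1+E+E_*)^{p+1}+8h\int f_t\,(1+E)^{p+1}\le Ch .
\end{multline}
Young's inequality $ux\le\Phi(u)+e^x-1$, with $x=(E-R)_+/2$, gives
\begin{equation}\label{eq:first}
\int f_t\,(E-R)_+\le2h+2\int_{E>R}e^{(E-R)/2}M\le Ch .
\end{equation}

\noindent{\sl Step 3. The tail.} Let $y(t):=h^{-1}\int f_t\,(E-R)_+^p$ and
$\vartheta:=\gamma/(2p-2)$. By H\"older's inequality and \eqref{eq:first},
$$
y^{1+\vartheta}\le C\,h^{-1}\int f_t\,(E-R)_+^{p+\gamma/2}.
$$
Lemma~\ref{lem:Povzner} and \eqref{eq:source} thus give
$y'\le-c\,y^{1+\vartheta}+CL^3$ on $[1,\infty)$. Whatever the value of $y(1)$, it follows
that $y(t)\le CL^3$ for $t\ge2$. Finally $s^{p-1}\ge L^4$, so that for $t\ge2$
$$
\int f_t\,(E-L-2s)_+\le s^{1-p}\int f_t\,(E-R)_+^p\le\frac{Ch}L .
$$
This is the last condition in \eqref{eq:PKh}. \qed

\section{From the Boltzmann to the Landau equation}\label{sec:main}

We call $(f_t)$ an \emph{admissible solution} for $m\in\KK$ if there are laws $m^n\to m$
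in $\KK$, and entropy solutions $f^n$ for $m^n$, such that $f_t^n\to f_t$ weakly in $L^1$
for every $t\ge0$ and $H(f_0^n)\to H(f_0)<\infty$. Every entropy solution is admissible.

\begin{theo}\label{theo:main}
(1) There is $\lambda_0=\lambda_0(\gamma,\kappa)>0$ such that every admissible solution,
for any law in $\KK$, satisfies
$$
H(f_t)\le2\,e^{-\lambda_0t}H(f_0),\qquad\forall\,t\ge0 .
$$

(2) Let $m\in\KK$ be singular and $0<a<2\lambda(m)$. There is $\eps_0>0$, and for each
$\bar H$ there is $C=C(\gamma,\kappa,m,a,\bar H)$, with the following property. If
$\tilde m\in\KK$ and $\dist(\tilde m,m)<\eps_0$, then every admissible solution for
$\tilde m$ with $H(f_0)\le\bar H$ satisfies
$$
H(f_t)\le C\,e^{-at}H(f_0),\qquad\forall\,t\ge0 .
$$
\end{theo}

\subsection{Uniform decay}
Since $H$ is weakly lower semicontinuous, it is enough to prove Theorem~\ref{theo:main}
for entropy solutions (with $\bar H+1$ in place of $\bar H$). Let $f$ be such a solution,
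with $h:=H(f_0)>0$. Let $K$ be given by Theorem~\ref{theo:tail}.

Suppose that $D_m(f_t)\ge\Lambda\,(H(f_t)-\eta h)$ for all $t\ge2$, for some
$\Lambda,\eta>0$. By \eqref{eq:Htheo}, the function $y:=H(f_t)-\eta h$ is nonincreasing
and satisfies $(1+\Lambda(t-s))\,y(t)\le y(s)$ for $2\le s\le t$. Iterating over fine
subdivisions, we obtain
\begin{equation}\label{eq:step}
H(f_t)\le\big(e^{-\Lambda(t-2)}+\eta\big)\,H(f_0),\qquad\forall\,t\ge2 .
\end{equation}

\begin{proof}[Proof of part (1) in Theorem~\ref{theo:main}]
Let $h_0$ be given by Theorem~\ref{theo:static}(2). We claim that
$D_m(f_t)\ge c\,(H(f_t)-h/4)$ for $t\ge2$. If $h\le h_0$, this follows from
Theorems~\ref{theo:tail} and~\ref{theo:static}(2). If $h>h_0$, then either
$H(f_t)\le h/4$ and there is nothing to prove, or $H(f_t)\ge h_0/4$ and
Theorem~\ref{theo:static}(1) applies.

By \eqref{eq:step}, there is $T=T(\gamma,\kappa)$ such that $H(f_T)\le H(f_0)/2$. Time
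translates of an entropy solution are entropy solutions, so we can iterate. The result
follows with $\lambda_0=(\log2)/T$.
\end{proof}

\begin{proof}[Proof of part (2) in Theorem~\ref{theo:main}]
Choose $T\ge2$ such that $e^{-2\lambda(m)(T-2)}\le\frac12e^{-aT}$, and set
$\eta:=\frac12e^{-aT}$. Let $\eps_0$ and $h_0$ be given by
Theorem~\ref{theo:static}(3). If $\dist(\tilde m,m)<\eps_0$ and $H(f_0)\le h_0$, then
Theorem~\ref{theo:tail} and \eqref{eq:step} give $H(f_T)\le e^{-aT}H(f_0)$. By iteration,
$H(f_t)\le e^{aT}e^{-at}H(f_0)$ for all $t$. In general, part (1) shows that the entropy
falls below $h_0$ within a time that depends only on $\lambda_0$ and $\bar H/h_0$, and we
restart from that time.
\end{proof}

\subsection{Existence of admissible solutions}

\begin{prop}\label{prop:exist}
Let $m\in\KK$ and $f_0\in\PP$ with $\int f_0|v|^4<\infty$. There is an admissible weak
solution starting from $f_0$. It satisfies \eqref{eq:mom} and
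\begin{equation}\label{eq:m4}
\int f_t\,E^2\le e^{Ct}\Big(1+\int f_0\,E^2\Big).
\end{equation}
\end{prop}

\begin{proof}
{\sl Step 1. Compactness.} With the notation of Lemma~\ref{lem:Povzner},
$$
\Delta_\theta(E^2+E_*^2)=\rho^2-\tfrac12(E-E_*)^2\le EE_* .
$$
This gives \eqref{eq:m4} for weak solutions whose moments are bounded up to $t=0$.

Let $m^n\to m$ obey the upper bound in \eqref{eq:K}, and let $f^n$ be weak solutions for
$m^n$. Assume that, uniformly in $n$, their entropies are bounded, their fourth moments
are locally bounded on $[0,\infty)$, and all their moments are locally bounded on
$(0,\infty)$. For $\varphi\in C_b^2$, \eqref{eq:Taylor} gives
$|\GG_{m^n}(\varphi+\varphi_*)|\le C_\varphi(1+r^4)$. So the functions
$t\mapsto\int f_t^n\varphi$ are locally equi-Lipschitz on $[0,\infty)$. By the theorems of
Ascoli and Dunford--Pettis, a subsequence converges weakly in $L^1$, locally uniformly in
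time, and so do the tensor squares. Along a further subsequence,
$\GG_{m^n}(\varphi+\varphi_*)\to\GG_m(\varphi+\varphi_*)$ a.e., with a polynomial bound,
for every test function. By Egorov's theorem and uniform integrability, the limit is a
weak solution for $m$.

\noindent{\sl Step 2. Cutoff kernels.} Let $m$ be given by a kernel
$B\le C_B(1+r^2)$, and let $f_0\in\PP$ have moments of all orders. For the bounded
kernels $B_k:=B\one_{r\le k}$, the classical theory \cite{Arkeryd} provides a global
solution which conserves mass, momentum and energy, keeps its moments finite, and
satisfies \eqref{eq:Htheo} with $s=0$. By \eqref{eq:momODE} with $c=0$, the moments are
locally bounded on $[0,\infty)$ uniformly in $k$. Step~1 gives a weak solution $f$ for
$m$.

The entropy production for $B_j$ is convex and lower semicontinuous in $F$, and it
increases with $j$. Letting $k\to\infty$ and then $j\to\infty$, we see that $f$ satisfies
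\eqref{eq:Htheo} with $s=0$.

Two solutions $f,g$ with locally bounded fourth moments are strong solutions in
$L^1(1+|v|^2)$. The conservation of energy in a collision gives the usual estimate
$$
\frac d{dt}\int|f-g|\,(1+|v|^2)\le C_B\iint(1+r^2)\,|f-g|\,(f_*+g_*)\,(1+|v_*|^2).
$$
By Gronwall's lemma such solutions are unique. Repeating the construction from $f_s$, we
obtain \eqref{eq:Htheo} for every $s$. Thus $f$ is an entropy solution.

\noindent{\sl Step 3. General laws.} For $n\ge2$, let $m_r^n$ be the image of
$m_r(d\theta)\otimes\one_{[0,1]}(\xi)\,d\xi$ under the map
$(\theta,\xi)\mapsto\max(\theta,2/n)-\xi/n$. It has mass $\Sigma(r)$, density at most
$n\Sigma(r)$ and support in $[1/n,\pi/2]$. Hence $m^n\in\KK$, $m^n\to m$, and Step~2
applies to $m^n$. Let $f_0^n\in\PP$ be obtained from $f_0\one_{|v|\le n}$ by normalizing
the mass, translating and dilating. Then $f_0^n\to f_0$ in $L^1(1+|v|^4)$ and
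$H(f_0^n)\to H(f_0)$. The corresponding entropy solutions satisfy \eqref{eq:mom} and
\eqref{eq:m4}, and Step~1 concludes the proof.
\end{proof}

\subsection{The grazing collision limit}
Let $\gamma\in(0,1]$. Consider kernels $B_\eps=r^\gamma b_\eps(\theta)$, with or without
cutoff, such that $\frac12b_\eps(\theta)\sin^3\theta\,d\theta\to16\,\delta_0$ weakly on
$[0,\pi/2]$ as $\eps\to0$. The value $\eps=0$ refers to the Landau equation, and
$\lambda_L$ denotes its spectral gap \eqref{eq:gap}.

\begin{cor}
Let $f_0\in\PP$ have a finite fourth moment, and let $f^\eps$ be the solutions given by
Proposition~\ref{prop:exist}. For every $a\in(0,\lambda_L)$ there are $\eps_0>0$ and $C$,
independent of $\eps$ and $t$, such that
$$
\|f_t^\eps-M\|_{L^1}\le C\,e^{-at},\qquad\forall\,t\ge0,\quad\forall\,\eps\in[0,\eps_0].
$$
Moreover the grazing limit holds uniformly in time:
$$
\sup_{t\ge0}\,e^{at}\,\|f_t^\eps-f_t^0\|_{(W^{1,\infty})'}\to0\quad\text{as }\eps\to0 .
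$$
\end{cor}

\begin{proof}
For small $\eps$ the laws belong to one class $\KK$, and they converge to the Landau law,
which is singular. Theorem~\ref{theo:main}(2) and Pinsker's inequality give the first
estimate.

By Step~1 in the proof of Proposition~\ref{prop:exist}, every sequence $\eps_n\to0$ has a
subsequence along which $f^{\eps_n}$ converges, locally uniformly in time, to a weak
solution of the Landau equation that satisfies \eqref{eq:m4}. For $\gamma\in(0,1]$ and a
datum with a finite moment of order greater than $2$, such a solution is unique
\cite{FH}. So the second assertion holds on bounded time intervals. Large times are
handled by the first estimate with some $a'\in(a,\lambda_L)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arkeryd} L.~Arkeryd, On the Boltzmann equation I, II,
\emph{Arch. Rational Mech. Anal.} 45 (1972), 1--34.

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux,
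\emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BM} C.~Baranger and C.~Mouhot, Explicit spectral gap estimates for the
linearized Boltzmann and Landau operators with hard potentials,
\emph{Rev. Mat. Iberoamericana} 21 (2005), 819--841.

\bibitem{Bobylev} A.~V.~Bobylev, The theory of the nonlinear spatially uniform Boltzmann
equation for Maxwell molecules, \emph{Soviet Sci. Rev. Sect. C} 7 (1988), 111--233.

\bibitem{BC} A.~V.~Bobylev and C.~Cercignani, On the rate of entropy production for the
Boltzmann equation, \emph{J. Stat. Phys.} 94 (1999), 603--618.

\bibitem{CT} J.~A.~Ca\~nizo and N.~Tassi, A uniform-in-time nonlocal approximation of the
standard Fokker--Planck equation, arXiv preprint, 2024.

\bibitem{Carr} K.~Carrapatoso, Exponential convergence to equilibrium for the homogeneous
Landau equation with hard potentials, \emph{Bull. Sci. Math.} 139 (2015), 777--805.

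\bibitem{DMV} L.~Desvillettes, C.~Mouhot and C.~Villani, Celebrating Cercignani's
conjecture for the Boltzmann equation, \emph{Kinet. Relat. Models} 4 (2011), 277--294.

\bibitem{DV} L.~Desvillettes and C.~Villani, On the spatially homogeneous Landau equation
for hard potentials II, \emph{Comm. Partial Differential Equations} 25 (2000), 261--298.

\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste, Logarithmic Sobolev inequalities for
finite Markov chains, \emph{Ann. Appl. Probab.} 6 (1996), 695--750.

\bibitem{DF} P.~G.~Dodds and D.~H.~Fremlin, Compact operators in Banach lattices,
\emph{Israel J. Math.} 34 (1979), 287--320.

\bibitem{DHYZ} R.~Duan, L.-B.~He, T.~Yang and Y.-L.~Zhou, Solutions to the non-cutoff
Boltzmann equation in the grazing limit, arXiv:2105.13606.

\bibitem{Foschi} D.~Foschi, Maximizers for the Strichartz inequality,
\emph{J. Eur. Math. Soc.} 9 (2007), 739--774.

\bibitem{FH} N.~Fournier and D.~Heydecker, Stability, well-posedness and regularity of
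the homogeneous Landau equation for hard potentials,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021), 1961--1987.

\bibitem{GMM} M.~P.~Gualdani, S.~Mischler and C.~Mouhot, Factorization of non-symmetric
operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).

\bibitem{LM} X.~Lu and C.~Mouhot, On measure solutions of the Boltzmann equation, part
II: rate of convergence to the equilibrium, \emph{J. Differential Equations} 258 (2015),
3742--3810.

\bibitem{MT} S.~Mischler and I.~Tristani, Uniform semigroup spectral analysis of the
discrete, fractional and classical Fokker--Planck equations,
\emph{J. \'Ec. polytech. Math.} 4 (2017), 389--433.

\bibitem{Mouhot} C.~Mouhot, Rate of convergence to equilibrium for the spatially
homogeneous Boltzmann equation with hard potentials, \emph{Comm. Math. Phys.} 261 (2006),
629--672.

\bibitem{Povzner} A.~Ya.~Povzner, On the Boltzmann equation in the kinetic theory of
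gases, \emph{Mat. Sb.} 58 (1962), 65--86.

\bibitem{Stein} E.~M.~Stein, Interpolation of linear operators,
\emph{Trans. Amer. Math. Soc.} 83 (1956), 482--492.

\bibitem{Strichartz} R.~S.~Strichartz, Restrictions of Fourier transforms to quadratic
surfaces and decay of solutions of wave equations, \emph{Duke Math. J.} 44 (1977),
705--714.

\bibitem{Szego} G.~Szeg\H o, \emph{Orthogonal polynomials}, 4th ed., Amer. Math. Soc.,
1975.

\bibitem{Tassi} N.~Tassi, Time asymptotics and scaling limits for a nonlocal
Fokker--Planck equation with heavy-tailed kernel, arXiv:2602.00375.

\bibitem{Tristani} I.~Tristani, Exponential convergence to equilibrium for the
homogeneous Boltzmann equation for hard potentials without cut-off,
\emph{J. Stat. Phys.} 157 (2014), 474--496.

\bibitem{Villani} C.~Villani, Cercignani's conjecture is sometimes true and always almost
true, \emph{Comm. Math. Phys.} 234 (2003), 455--490.

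\bibitem{WL} Q.~Wang and Z.~Li, The strong Cercignani inequality for the Boltzmann
equation with and without exponential moments, arXiv:2612.30248.

\end{thebibliography}

\end{document}
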